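\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Exact Multiplicity for the $H$-System with Circular Boundary Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all solutions of $\Delta u=2H\,u_x\times u_y$ on the unit disc whose boundary values run once, at constant speed, around a circle of radius $R$. For $0<HR<1$ there are exactly two, the small and the large spherical cap. No conformality, immersedness, stability or energy bound is assumed.

This follows from a symmetry theorem for maps into any compact Lie algebra. We also show that the count fails for multiply covered circles and for arbitrarily small perturbations of the boundary values.
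\\

\noindent K{\tiny EY} W{\tiny ORDS}.\, $H$-system, Dirichlet problem, spherical cap, rotational symmetry.

\noindent MSC C{\tiny LASSIFICATION} (2020).\, 35J57, 53A10, 58E12.
\end{abstract}

\section{Introduction}

A soap film which spans a wire and supports a pressure difference has constant mean curvature. The analytic theory of such films rests on the Dirichlet problem for the \emph{$H$-system},
\begin{equation}\label{HS}
\Delta u=2H\,u_x\times u_y\quad\text{in } D\,,\qquad u=\gamma\quad\text{on }\partial D\,,
\end{equation}
where $D$ is the unit disc, $u$ takes values in ${\bf R}^3$ and $H\neq 0$ is a constant. After a reflection we may take $H>0$. A solution which is also conformal parameterizes a branched surface of mean curvature $H$. \emph{Conformality is not part of problem \eqref{HS}}, and for general $\gamma$ the solutions are not conformal.

When $H\sup|\gamma|<1$, Hildebrandt \cite{Hil} found a ``small'' solution. Brezis and Coron \cite{BC} proved that for non constant $\gamma$ there is also a ``large'' one, as Rellich had conjectured (see also \cite{St}). For constant $\gamma$ the solution is unique by a theorem of Wente \cite{W2}. Solutions with several bubbles were studied by Chanillo and Malchiodi \cite{CM}.

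The model case for this theory is
\begin{equation}\label{circle}
\gamma(e^{it})=\left(R\cos t,R\sin t,0\right),\qquad R>0\,.
\end{equation}
For $HR<1$ the two spherical caps through the circle give explicit solutions, while for $HR>1$ the flux argument of Heinz \cite{He} shows that there are none. To our knowledge, it has remained undecided since \cite{BC} whether the caps are the only solutions. The same question for harmonic maps into $S^2$ is Open Problem 3.1 in Brezis's list \cite{Br}.

In this paper we prove that they are: problem \eqref{HS} with the data \eqref{circle} has exactly two solutions if $HR<1$ and exactly one if $HR=1$ (Theorem \ref{count}). We deduce this from a result about the system $\Delta u=2H[u_x,u_y]$ for maps into a compact Lie algebra. If the boundary curve is an orbit of the rotations generated by an element $\xi$, and $\ad_\xi$ has no eigenvalues other than $0$ and $\pm i$, then every solution is equivariant (Theorem \ref{symmetry}). For a family of matrix valued problems this gives exactly $2^m$ solutions (Theorem \ref{matrix}).

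The closest earlier work is the recent proof, by Maximo and Nunes \cite{MN} and independently by Espinar \cite{Es}, that an immersed constant mean curvature disc bounded by a circle is a spherical cap. For other space forms see \cite{Lo}. That theorem applies to a solution of \eqref{HS} only after it is known to be a conformal immersion, which for us is part of the conclusion. Our strategy is that of \cite{MN}: take a primitive of the force form and compare the area enclosed by its boundary curve with the energy of that curve, using Hurwitz's inequality \cite{Hu}. In \cite{MN} both quantities are computed from the Darboux frame of the immersion. Here the area is obtained from a local identity which holds for every solution and in every Lie algebra, and the energy is controlled by the Hopf differential. We also recall that a solution of Brezis's harmonic map problem was announced in 2026, based on a conjugate potential, the Pohozaev identity and the planar isoperimetric inequality. We have not been able to consult that work, and claim no priority for this combination of tools.

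The rigidity is delicate. In Section \ref{sharp} we show that the $k$-fold circle, $k\geq 2$, has a continuum of solutions whenever $H^2R^2<1-1/k^2$. We also find boundary values arbitrarily close to \eqref{circle} which admit a third solution, of arbitrarily large energy.

\section{The Force Potential}

Let $\mathfrak g$ be a real, finite dimensional Lie algebra with a positive definite inner product satisfying $\langle [X,Y],Z\rangle=\langle X,[Y,Z]\rangle$. Thus each map $\ad_X:=[X,\cdot\,]$ is skew symmetric, and $e^{\ad_X}$ is an orthogonal automorphism of $\mathfrak g$. The basic example is ${\bf R}^3$ with the cross product. We consider maps $u:\overline D\rightarrow\mathfrak g$, smooth up to the boundary, such that
\begin{equation}\label{LS}
\Delta u=2H\,[u_x,u_y]\,.
\end{equation}
For problem \eqref{HS} smoothness is no restriction, since weak solutions of finite energy with smooth boundary values are smooth on $\overline D$ (see \cite{W1}, \cite{BC}). We write $z=x+iy=re^{it}$, and $\oint$ denotes integration over $\partial D$ with respect to $t$.

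By \eqref{LS} and the invariance of the inner product, $\Delta u$ is orthogonal to $u_x$ and $u_y$. Hence
$$\Phi:=|u_x|^2-|u_y|^2-2i\langle u_x,u_y\rangle$$
is holomorphic. On $\partial D$ we have $z^2\Phi=|u_r|^2-|u_t|^2-2i\langle u_r,u_t\rangle$. Since $z^2\Phi$ vanishes at the origin, the mean value property gives the Pohozaev identities
\begin{equation}\label{Poh}
\oint\left(|u_r|^2-|u_t|^2\right)dt=0\,,\qquad\quad \oint\langle u_r,u_t\rangle\,dt=0\,.
\end{equation}

Next, put $*du:=u_x\,dy-u_y\,dx$. Equation \eqref{LS} says that the one-form $*du-H[u,du]$ is closed. As $D$ is simply connected, there is a smooth map $F:\overline D\rightarrow \mathfrak g$ with
\begin{equation}\label{F}
F_x=-u_y-H[u,u_x]\,,\qquad\quad F_y=u_x-H[u,u_y]\,.
\end{equation}
We call $F$ the \emph{force potential}. Its boundary values form a closed curve with velocity
\begin{equation}\label{Ft}
F_t=u_r-H[u,u_t]\,.
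\end{equation}

The area enclosed by this curve is determined by the Cauchy data of $u$.

\begin{prop}\label{area} Every solution of \eqref{LS} satisfies
\begin{equation}\label{areaid}
\oint [F,F_t]\,dt=\oint\left([u,u_t]+2H\ad_u^2u_r-H^2\ad_u^3u_t\right)dt\,.
\end{equation}
\end{prop}
{\it Proof.\:} A computation, given in Appendix A, shows that
\begin{equation}\label{local}
2\,[F_x,F_y]\,dx\wedge dy=d\left([u,du]+2H\ad_u^2(*du)-H^2\ad_u^3du\right).
\end{equation}
The left hand side is $d\,[F,dF]$, and $*du=u_r\,dt$ along $\partial D$. The statement follows from Stokes' Theorem. {\bf q.e.d.}
\\

We will also need the following standard uniqueness property.

\begin{lemma}\label{cauchy} If $u$ and $v$ solve \eqref{LS}, and $u=v$ and $u_r=v_r$ hold on $\partial D$, then $u\equiv v$.
\end{lemma}
{\it Proof.\:} The difference $w:=u-v$ satisfies $|\Delta w|\leq C|\nabla w|$ on $\overline D$. On $\partial D$ both $w$ and $\nabla w$ vanish. Hence so do $\Delta w$ and the tangential derivative of $\nabla w$, and therefore all second derivatives of $w$. The extension of $w$ by zero is then of class $\mathcal C^2$ on the plane and satisfies the same inequality. A solution of this inequality which vanishes on an open set vanishes identically, by Aronszajn's unique continuation theorem \cite{Ar}. {\bf q.e.d.}

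\section{Symmetry of Solutions}

Throughout this section we fix $\xi\in\mathfrak g$ such that
\begin{equation}\label{xi}
\text{the eigenvalues of }\ad_\xi\text{ belong to }\{0,i,-i\}\,,
\end{equation}
and we write $\mathcal R_t:=e^{t\ad_\xi}$. By \eqref{xi}, $\mathcal R_t$ is $2\pi$ periodic. For $\mathfrak g={\bf R}^3$ and $\xi=E_3$, it is the rotation through the angle $t$ about the vertical axis.

The first lemma is Hurwitz's inequality \cite{Hu}, written for curves in $\mathfrak g$.

\begin{lemma}\label{hurwitz} Every smooth $2\pi$ periodic curve $F$ in $\mathfrak g$ satisfies
$$\oint\langle\xi,[F,F_t]\rangle\,dt\leq\oint|F_t|^2\,dt\,.$$
If equality holds, then $F_t=\mathcal R_tB$ for a vector $B$ in the image of $\ad_\xi$.
\end{lemma}
{\it Proof.\:} The complexification of $\mathfrak g$ is the orthogonal sum of the eigenspaces $\mathfrak g_l$, $l=0,\pm1$, on which $\ad_\xi=il$. Expand
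$$F=\sum_{n\in{\bf Z}}\ \sum_{l=-1}^{1}F_{n,l}\,e^{int}\,,\qquad F_{n,l}\in\mathfrak g_l\,.$$
Since $\langle\xi,[F,F_t]\rangle=\langle\ad_\xi F,F_t\rangle$, Parseval's identity gives
$$\oint\left(|F_t|^2-\langle\xi,[F,F_t]\rangle\right)dt=2\pi\sum_{n,l}n(n-l)\,|F_{n,l}|^2\,.$$
For an integer $n$ and $|l|\leq1$ we have $n(n-l)\geq0$, with equality only if $n=0$ or $n=l$. This proves the inequality. In the case of equality,
$$F_t=iF_{1,1}e^{it}-iF_{-1,-1}e^{-it}=\mathcal R_tB\,,$$
where $B:=\ad_\xi(F_{1,1}+F_{-1,-1})$. {\bf q.e.d.}
\\

When the boundary values are an orbit of $\mathcal R_t$, the force potential of every solution attains equality.

\begin{theorem}\label{symmetry} Assume \eqref{xi} and let $A\in\mathfrak g$. If $u$ is a solution of \eqref{LS} with $u(e^{it})=\mathcal R_tA$, then there is a vector $B$ in the image of $\ad_\xi$ such that
\begin{equation}\label{neumann}
u_r(e^{it})=\mathcal R_t\left(B+H[A,[\xi,A]]\right).
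\end{equation}
Moreover, $u(e^{is}z)=\mathcal R_su(z)$ holds for all $s\in{\bf R}$ and $z\in\overline D$.
\end{theorem}
{\it Proof.\:} On $\partial D$ we have $u_t=[\xi,u]$, that is, $\ad_u\xi=-u_t$. Since $\ad_u$ is skew symmetric, on $\partial D$ we obtain
\begin{align*}
\langle\xi,[u,u_t]\rangle&=-\langle\ad_u\xi,u_t\rangle=|u_t|^2\,,\\
\langle\xi,\ad_u^2u_r\rangle&=\langle\ad_u^2\xi,u_r\rangle=-\langle[u,u_t],u_r\rangle\,,\\
\langle\xi,\ad_u^3u_t\rangle&=\langle\ad_u^2\xi,[u,u_t]\rangle=-\big|[u,u_t]\big|^2\,.
\end{align*}
Taking the inner product of \eqref{areaid} with $\xi$, and using \eqref{Ft}, we get
\begin{align*}
\oint\langle\xi,[F,F_t]\rangle\,dt&=\oint\left(|u_t|^2-2H\langle[u,u_t],u_r\rangle+H^2\big|[u,u_t]\big|^2\right)dt\\
&=\oint|F_t|^2\,dt+\oint\left(|u_t|^2-|u_r|^2\right)dt\,.
\end{align*}
The last integral vanishes by \eqref{Poh}. Thus equality holds in Lemma \ref{hurwitz}, and $F_t=\mathcal R_tB$. Since $[u,u_t]=\mathcal R_t[A,[\xi,A]]$, equation \eqref{Ft} gives \eqref{neumann}.

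For fixed $s$, the map $v(z):=\mathcal R_{-s}u(e^{is}z)$ also solves \eqref{LS}. It has the same boundary values as $u$ and, by \eqref{neumann}, the same normal derivative. Lemma \ref{cauchy} yields $v\equiv u$. {\bf q.e.d.}

\section{Global Results for Circular Boundary Values}

We return to ${\bf R}^3$. The inverse stereographic projection
$$\sigma(w):=\frac{\left(2\,\Re w,\,2\,\Im w,\,|w|^2-1\right)}{1+|w|^2}$$
satisfies $\Delta\sigma=-|\nabla\sigma|^2\sigma=2\,\sigma_x\times\sigma_y$. By conformal invariance, $H^{-1}\sigma\circ g$ plus any constant vector solves the $H$-system for every meromorphic function $g$.

For $HR\leq1$ define
\begin{equation}\label{caps}
u_\pm(z):=\frac1H\left(\sigma(a_\pm z)-\frac{a_\pm^2-1}{a_\pm^2+1}\,E_3\right),\qquad a_\pm:=\frac{1\pm\sqrt{1-H^2R^2}}{HR}\,.
\end{equation}
The numbers $a_\pm$ are the roots of $2a=HR(1+a^2)$, so both maps have the boundary values \eqref{circle}. They parameterize the large and the small cap, respectively. With $e_r:=(\cos t,\sin t,0)$ and $e_t:=(-\sin t,\cos t,0)$, differentiation gives
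\begin{equation}\label{capdata}
\partial_ru_\pm=\mp R\sqrt{1-H^2R^2}\;e_r+HR^2E_3\qquad\text{on }\partial D\,.
\end{equation}

\begin{theorem}\label{count} Let $H>0$ and let $\gamma$ be given by \eqref{circle}. Then the solutions of \eqref{HS} are as follows:
\begin{enumerate}[(i)]
\item If $HR<1$, there are exactly two, $u_-$ and $u_+$.
\item If $HR=1$, there is exactly one, the hemisphere $u_-=u_+$.
\item If $HR>1$, there are none.
\end{enumerate}
\end{theorem}
{\it Proof.\:} Let $u$ be a solution. We apply Theorem \ref{symmetry} with $\xi=E_3$ and $A=RE_1$. The image of $\ad_\xi$ is the horizontal plane and $[A,[\xi,A]]=R^2E_3$. Hence, for some real constants $p$ and $q$,
$$u_r=p\,e_r+q\,e_t+HR^2E_3\,,\qquad u_t=R\,e_t\qquad\text{on }\partial D\,.$$
The identities \eqref{Poh} now read $q=0$ and $p^2=R^2(1-H^2R^2)$. This is impossible if $HR>1$. Otherwise, \eqref{capdata} shows that $u$ has the same Cauchy data as $u_-$ or $u_+$, and we conclude with Lemma \ref{cauchy}. {\bf q.e.d.}

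\begin{remark} Since \eqref{HS} is conformally invariant, the same count holds on any smoothly bounded, simply connected domain when $\gamma$ is the trace of a Riemann map onto a planar round disc of radius $R$.
\end{remark}

So far we have used only one component of \eqref{areaid}. The others give exact counts in higher rank.

Let $\mathfrak g=\mathfrak u(2m)$ with $\langle X,Y\rangle=-2\operatorname{tr}(XY)$, and let $\xi=\frac i2\diag(I_m,-I_m)$. For a complex $m\times m$ matrix $Z$, put
$$M(Z):=\begin{pmatrix}0&Z\\-Z^*&0\end{pmatrix},\qquad \mu(Z):=[M(Z),M(iZ)]=2i\diag\left(ZZ^*,-Z^*Z\right).$$
The image of $\ad_\xi$ consists of the matrices $M(Z)$, and $\mathcal R_tM(Z)=M(e^{it}Z)$. For $m=1$, the matrices $M(1/2)$, $M(i/2)$, $\xi$ form an orthonormal basis which identifies $\mathfrak{su}(2)$ with ${\bf R}^3$ and the bracket with the cross product.

\begin{theorem}\label{matrix} Let $Z=\frac12\diag(R_1,\dots,R_m)$ with $0<HR_j<1$, and assume that the numbers $R_j^2(1-H^2R_j^2)$ are distinct. Then \eqref{LS} has exactly $2^m$ solutions in $\mathfrak u(2m)$ with $u(e^{it})=M(e^{it}Z)$. They are the direct sums of $m$ spherical caps.
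\end{theorem}
{\it Proof.\:} Let $u$ be a solution and put $A:=M(Z)$. By Theorem \ref{symmetry}, $F_t=M(e^{it}W)$ for some matrix $W$. Thus the boundary values of $F$ are $M(-ie^{it}W)$ plus a constant, and the left hand side of \eqref{areaid} equals $2\pi\mu(W)$.

On the right hand side we substitute $u_r=F_t+H[u,u_t]$ from \eqref{Ft}. The integrand becomes
$$[u,u_t]+2H\ad_u^2F_t+H^2\ad_u^3u_t\,.$$
The first term is $\mu(Z)$. The second is $2H\mathcal R_t\ad_A^2M(W)$, which has mean zero because $\ad_A^2M(W)$ is block off-diagonal. For the third, matrix multiplication gives
$$[A,\mu(Z)]=M(-4iZ^3)\,,\qquad \ad_u^3u_t=\ad_A^2\mu(Z)=-8i\diag(Z^4,-Z^4)\,.$$
Therefore \eqref{areaid} is equivalent to
$$WW^*=W^*W=Z^2-4H^2Z^4\,.$$
In particular $W$ commutes with this diagonal matrix. Its entries are distinct by hypothesis, so $W$ is diagonal.

It follows that the Cauchy data of $u$ are fixed under conjugation by $\diag(U,U)$ for every diagonal unitary matrix $U$. By Lemma \ref{cauchy} the same is true of $u$, so its four $m\times m$ blocks are diagonal. Hence $u$ is a direct sum of $m$ solutions with values in $\mathfrak u(2)$. The trace of each summand is harmonic and vanishes on $\partial D$, so the summands take values in $\mathfrak{su}(2)={\bf R}^3$. The $j$-th one has the boundary values \eqref{circle} with $R=R_j$, and by Theorem \ref{count} it is one of two caps. Conversely, each of the $2^m$ choices is a solution. {\bf q.e.d.}

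\section{Multiply Covered and Perturbed Circles}\label{sharp}

In this section we show that neither the hypothesis \eqref{xi} nor the exact form of the boundary values can be dropped. In both cases, the additional solutions are detected by their Morse index.

Solutions of \eqref{HS} are the critical points, for fixed boundary values, of
$$E[u]:=\int_D|\nabla u|^2+\frac{4H}3\,V[u]\,,\qquad V[u]:=\int_D\langle u,u_x\times u_y\rangle\,.$$
If $u$ is a solution and $v\in H^1_0(D,{\bf R}^3)$, then
\begin{equation}\label{expansion}
E[u+v]=E[u]+Q_u[v]+\frac{4H}3\,V[v]\,,
\end{equation}
where
$$Q_u[v]:=\int_D\left(|\nabla v|^2+4H\langle u,v_x\times v_y\rangle\right).$$
The \emph{index} of $u$ is the index of the quadratic form $Q_u$.

We use the theorem of Brezis and Coron \cite{BC} in the form given by its proof. Let $\gamma$ be smooth and non constant, with $H\sup|\gamma|<1$. Then there is a solution $\underline u$ for which $Q_{\underline u}$ is positive definite. The infimum of $Q_{\underline u}$ over $\{V=1\}$ is attained, and for a suitable non zero multiple $v$ of a minimizer, $\overline u:=\underline u+v$ is a second solution.

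\begin{lemma}\label{index} Under these assumptions on $\gamma$, problem \eqref{HS} has at least two solutions of index at most one.
\end{lemma}
{\it Proof.\:} The solution $\underline u$ has index zero. By homogeneity and \eqref{expansion}, $v$ minimizes $w\mapsto E[\underline u+w]$ on the level set $\{V[w]=V[v]\}$. This set is a regular hypersurface near $v$, since $dV_v(v)=3V[v]\neq0$. As $\overline u$ is an unconstrained critical point, $Q_{\overline u}$ is non negative on the hyperplane $\ker dV_v$. {\bf q.e.d.}
\\

Suppose now that $u=H^{-1}\nu$ plus a constant vector, where $\nu=\sigma\circ g$ and $g$ is meromorphic near $\overline D$. For $v=f\nu$ with $f\in H^1_0(D)$ we have
$$|\nabla v|^2=|\nabla f|^2+f^2|\nabla\nu|^2\,,\qquad \langle\nu,v_x\times v_y\rangle=-\tfrac12f^2|\nabla\nu|^2\,.$$
Since $v_x\times v_y$ has integral zero, the constant vector does not contribute, and
\begin{equation}\label{jacobi}
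Q_u[f\nu]=\int_D\left(|\nabla f|^2-|\nabla\nu|^2f^2\right).
\end{equation}

We first take $\xi=kE_3$, which violates \eqref{xi} for $k\geq2$.

\begin{prop} Let $k\geq2$ be an integer and let $\gamma(e^{it})=(R\cos kt,R\sin kt,0)$. If $H^2R^2<1-1/k^2$, then \eqref{HS} has a solution which is not equivariant under rotations. Consequently, it has a continuum of solutions.
\end{prop}
{\it Proof.\:} Suppose that $u$ is equivariant, i.e., $u(e^{is}z)$ is obtained from $u(z)$ by the rotation through $ks$ about the vertical axis. Then, on $\partial D$,
$$u_r=p\,e_r(kt)+q\,e_t(kt)+b\,E_3$$
with constant coefficients. Integrating \eqref{Ft} gives $b=kHR^2$, and \eqref{Poh} gives $q=0$ and $p^2=k^2R^2(1-H^2R^2)$. By \eqref{capdata} and Lemma \ref{cauchy}, $u$ is one of the two maps $u_\pm(z^k)$.

We claim that $u_+(z^k)$ has index at least two. For this map $g=a_+z^k$. Putting $\rho:=\log(a_+r^k)$, we have $r^2|\nabla\nu|^2=2k^2\cosh^{-2}\rho$. A direct substitution shows that the smooth function
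$$f:=\left(\frac1k-\tanh\rho\right)r\cos t$$
solves $\Delta f+|\nabla\nu|^2f=0$. As $r$ goes from $0$ to $1$, $\tanh\rho$ increases from $-1$ to $\sqrt{1-H^2R^2}>1/k$. Thus $f$ is a sign changing Dirichlet eigenfunction, with eigenvalue zero, on a smaller concentric disc. By strict domain monotonicity, the second Dirichlet eigenvalue of $-\Delta-|\nabla\nu|^2$ on $D$ is negative. The claim follows from \eqref{jacobi}.

Hence at most one equivariant solution has index at most one, and Lemma \ref{index} provides a solution which is not equivariant. Its orbit under the rotations which preserve $\gamma$ is a circle of distinct solutions. {\bf q.e.d.}
\\

Finally, the count in Theorem \ref{count} is not stable under perturbation.

\begin{prop} Let $HR<1$ and let $N\geq2$ be an integer. Every $\mathcal C^\infty$ neighborhood of \eqref{circle} contains real analytic boundary values for which \eqref{HS} has at least three solutions. One of them has index at least $N$ and Dirichlet integral larger than $8\pi(N-1)/H^2$.
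\end{prop}
{\it Proof.\:} Fix distinct points $z_1,\dots,z_N$ in $D$. For $\epsilon>0$, let $u_\epsilon$ be obtained from $u_-$ by replacing $a_-z$ in \eqref{caps} with
$$g_\epsilon(z):=a_-z+\sum_{j=1}^N\frac{\epsilon}{z-z_j}\,.$$
Then $u_\epsilon$ solves the $H$-system. Its boundary values $\gamma_\epsilon$ are real analytic and converge smoothly to \eqref{circle} as $\epsilon\rightarrow0$.

In the variable $w=(z-z_j)/\epsilon$, the maps $\sigma\circ g_\epsilon$ converge smoothly on compact subsets of the plane to $\nu_j:=\sigma(a_-z_j+1/w)$, whose Dirichlet integral is $8\pi$. This gives the stated bound on the Dirichlet integral of $u_\epsilon$ for small $\epsilon$.

A logarithmic cut-off of the constant function gives a compactly supported $f_j(w)$ with $\int|\nabla f_j|^2<\int|\nabla\nu_j|^2f_j^2$. For small $\epsilon$, the $N$ functions $f_j((z-z_j)/\epsilon)$ have disjoint supports in $D$, and each makes \eqref{jacobi} negative. So $u_\epsilon$ has index at least $N$. Since $H\sup|\gamma_\epsilon|<1$ for small $\epsilon$, Lemma \ref{index} supplies two other solutions. {\bf q.e.d.}

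\section*{Appendix A. The Local Identity}

Here we verify \eqref{local}. We abbreviate $L:=\ad_u$ and
$$J:=[u_x,u_y]\,,\qquad S:=[u_x,Lu_x]+[u_y,Lu_y]\,,\qquad P:=[Lu_x,Lu_y]\,,$$
and we omit the factor $dx\wedge dy$ from two-forms. From \eqref{F},
$$[F_x,F_y]=[-u_y-HLu_x\,,\,u_x-HLu_y]=J+HS+H^2P\,.$$

The exterior derivative of $[u,du]$ is $2J$. Next, using $[u_x,u_x]=[u_y,u_y]=0$ and then \eqref{LS},
$$d\left(L^2(*du)\right)=\partial_x(L^2u_x)+\partial_y(L^2u_y)=S+L^2\Delta u=S+2HL^2J\,.$$

For the last term, the second derivatives of $u$ cancel and we are left with
\begin{align*}
d\left(L^3du\right)&=\partial_x(L^3u_y)-\partial_y(L^3u_x)\\
&=\left([u_x,L^2u_y]+[L^2u_x,u_y]\right)+L\left([u_x,Lu_y]+[Lu_x,u_y]\right)+2L^2J\,.
\end{align*}
By the Jacobi identity $L$ is a derivation of $\mathfrak g$. Hence the first parenthesis equals $L^2J-2P$ and the second equals $LJ$, so that
$$d\left(L^3du\right)=4L^2J-2P\,.$$

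Adding the three contributions, the right hand side of \eqref{local} is
$$2J+2H\left(S+2HL^2J\right)-H^2\left(4L^2J-2P\right)=2\left(J+HS+H^2P\right),$$
which is $2[F_x,F_y]$.

\end{document}
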